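\documentclass[11pt,letterpaper,oneside]{amsart}
\usepackage[body={6in,9in}]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cH}{\mathrm{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
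\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[The curves $y^2=x^p+n$ and Tate-Shafarevich groups]{The curves $y^2=x^p+n$ and Tate-Shafarevich groups with prescribed $p$-part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq5$ be prime and let $J_n$ be the Jacobian of $y^2=x^p+n$ over $\Q$. We show that for every finite abelian $p$-group $H$ there are infinitely many $n$ with $\Sha(J_n)[p^\infty]\simeq H\times H$. We also determine exactly which finite groups occur as $\Sha(A)[p^\infty]$ when $A$ runs through the quotients $J_n/J_n[(1-\zeta_p)^i]$. In particular, for every $r\geq0$, even or odd, there are geometrically simple abelian varieties $A/\Q$ of dimension $(p-1)/2$ with $\Sha(A)[p^\infty]\simeq(\Z/p\Z)^r$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the problem of deciding which finite groups occur as the $p$-primary part of the Tate-Shafarevich group of a geometrically simple abelian variety over $\Q$. For each prime $p\geq5$ we solve it completely for a classical family of abelian varieties of dimension $(p-1)/2$, by combining Tamagawa ratios with an equidistribution argument for higher descents.

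\subsection{Results}

Fix a prime $p\geq5$ and a primitive $p$-th root of unity $\zeta$, and put $g=(p-1)/2$. For a non-zero integer $n$, let $J_n$ be the Jacobian of the genus $g$ curve
\[C_n\colon y^2=x^p+n\]
over $\Q$. The automorphism $(x,y)\mapsto(\zeta x,y)$ gives $J_n$ complex multiplication by $\Z[\zeta]$ over $\Q(\zeta)$. The CM type $\{1,\ldots,g\}$ is primitive, so $J_n$ is geometrically simple \cite[\S8.4]{Shimura}. Unless another field is indicated, $\Sha(A)$ means $\Sha(A/\Q)$.

If $\Sha(J_n)[p^\infty]$ is finite, then the Cassels-Tate pairing shows that it has the form $H\times H$. Our first theorem says that there is no further restriction.

\begin{thm}\label{jacobian}
Let $H$ be a finite abelian $p$-group. There are infinitely many squarefree integers $t$ such that $J_{-t^2}(\Q)$ is finite and
\[\Sha(J_{-t^2})[p^\infty]\simeq H\times H.\]
\end{thm}

Geometrically simple abelian varieties over $\Q$ with $\Sha(A)[p]\neq0$ were constructed for every $p$ by Shnidman and Weiss \cite{SW}, and Flynn and Shnidman \cite{FS} showed that $\Sha(A)[p]$ can be arbitrarily large in dimension $p-1$. Earlier, McCallum \cite{McCallum} had found elements of order $p$ for Jacobians of Fermat quotients over $\Q(\zeta)$. These results produce subgroups of exponent $p$. They do not prescribe the whole $p$-primary part.

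For $p=2$, the analogue of Theorem \ref{jacobian} for quadratic twists of elliptic curves follows from the work of Smith \cite{Smith}. His theory also covers twists by an automorphism of odd prime order, provided that the automorphism is defined over the ground field. This is not the case for $J_n$ over $\Q$. In the similar family $x^3+y^3=n$, Koymans and Smith \cite{KS} study the distribution of the $3$-Selmer group. For $p\geq5$ we know of no earlier family of geometrically simple abelian varieties over $\Q$, of bounded dimension, in which $\Sha$ was shown to contain elements of unbounded $p$-power order.

More groups appear once we move away from the principal polarization. For $i\geq0$, the subgroup $J_n[(1-\zeta)^i]$ is defined over $\Q$, and we set
\[A_{n,i}=J_n/J_n[(1-\zeta)^i].\]
Up to isomorphism, this depends only on $i$ modulo $p-1$. Call a finite abelian $p$-group \emph{balanced} if it is a direct sum of groups of the form
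\[\Z/p^a\Z\times\Z/p^a\Z\qquad\text{or}\qquad\Z/p^a\Z\times\Z/p^{a+1}\Z,\qquad a\geq0.\]

\begin{thm}\label{classification}
For a finite abelian $p$-group $H$, the following are equivalent.
\begin{enumerate}
\item $H$ is balanced.
\item $\Sha(A_{n,i})[p^\infty]\simeq H$ for some $n$ and $i$.
\item There is an $i$ such that, for infinitely many squarefree $t$, the group $A_{-t^2,i}(\Q)$ is finite and $\Sha(A_{-t^2,i})[p^\infty]\simeq H$.
\end{enumerate}
\end{thm}

\begin{rmk}
Suppose some prime $q\nmid2p$ satisfies $p\nmid\ord_q(n)$. Then an element of inertia at $q$ acts on $T_pJ_n$ as $\zeta$, so every Galois-stable lattice is a $\Z_p[\zeta]$-lattice. For such $n$, the $A_{n,i}$ exhaust the isogeny class of $J_n$ over $\Q$, up to isogenies of degree prime to $p$.
\end{rmk}

Every elementary abelian $p$-group is balanced, which gives the following.

\begin{cor}\label{elementary}
For every $r\geq0$, there are infinitely many geometrically simple abelian varieties $A/\Q$ of dimension $(p-1)/2$ with $\Sha(A)[p^\infty]\simeq(\Z/p\Z)^r$.
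\end{cor}

Tate-Shafarevich groups of non-square order were first found by Poonen and Stoll \cite{PS}. Stein \cite{Stein} and Keil \cite{Keil} gave examples in which an odd prime occurs to an odd power, and Konstantinou \cite{Kon} showed that every square class occurs. The examples of Stein, Keil and Konstantinou for odd primes are geometrically isogenous to products of elliptic curves, while those of Corollary \ref{elementary} are geometrically simple. On the other hand, Konstantinou proves finiteness of the whole group $\Sha$. Our results are unconditional, but they concern only its $p$-primary part.

\subsection{Methods and outline}

Let $K=\Q(\zeta)$. In Section \ref{sec:graded} we view $\Sha(J_n/K)[p^\infty]$ as a graded $\Z_p[\zeta]$-module whose graded pieces are the groups $\Sha(A_{n,i})[p^\infty]$. The Cassels-Tate pairing then shows that these groups are balanced. It remains to realize enough graded modules.

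The orders of consecutive graded pieces differ by a Selmer ratio, which is a product of local terms, as in \cite{Cassels}. In Section \ref{sec:ratios} we adjust these ratios, and then the whole $(1-\zeta)$-Selmer group, by twisting with primes $q\not\equiv1\pmod p$. This Selmer group was studied by Stoll \cite{Stoll}, and the Chebotarev argument is of the kind used by Mazur and Rubin \cite{MR}.

In Section \ref{sec:sha} we twist further, by primes at which all the relevant local cohomology vanishes. These leave the $(1-\zeta)$-Selmer group unchanged but move the higher Selmer groups. We write the $p^e$-Selmer group as an intersection of two maximal isotropic submodules, in the spirit of \cite{BKLPR}, and hence as the kernel of a Hermitian matrix. Theorems \ref{jacobian} and \ref{classification} follow once we know that this matrix takes every value allowed by its symmetries.

That statement is proved in Section \ref{sec:equi}, and the central idea is Smith's \cite{Smith}: an alternating sum of higher descent data over a cube of twists is a Frobenius symbol, and Cauchy-Schwarz converts this into equidistribution. For a one-dimensional cube, the symbol is the analogue of the one Morgan \cite{Morgan} uses to vary the Cassels-Tate pairing. We do not use the theorems of these papers. We obtain the cube relation from a single Selmer group over a quotient of a group ring, which takes care of the Galois action on $\mu_p$. Since we only want existence, the ordinary Chebotarev density theorem is the only analytic input. Section \ref{sec:examples} contains some examples.

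\section{Jacobians with multiplication by $\Z[\zeta]$}\label{sec:graded}

Write $G_F$ for the absolute Galois group of a field $F$. Let $\Delta=\Gal(K/\Q)$, let $\omega\colon\Delta\to\Z_p^\times$ be the Teichm\"uller character, and let $\sO=\Z_p[\zeta]$. Choose $\pi\in\sO$ with $\pi^{p-1}=-p$. Then $\pi/(1-\zeta)$ is a unit, and $\sigma(\pi)=\omega(\sigma)\pi$ for $\sigma\in\Delta$. Complex conjugation, written $a\mapsto\bar a$, sends $\pi$ to $-\pi$. On $\Z[\zeta]$ it is the Rosati involution.

A \emph{graded module} is an $\sO$-module $X$ with a semilinear action of $\Delta$. For $j\in\Z/(p-1)\Z$, we write $X^{(j)}$ for its $\omega^j$-eigenspace, whose elements are \emph{homogeneous of degree $j$}. Multiplication by $\pi$ raises degrees by one.

\begin{lemma}\label{pieces}
We have $\Sha(A_{n,i})[p^\infty]\simeq\Sha(J_n/K)[p^\infty]^{(i)}$.
\end{lemma}

\begin{proof}
Since $p\nmid\#\Delta$, the left side is $\Sha(A_{n,i}/K)[p^\infty]^\Delta$. The endomorphism $(1-\zeta)^i$ induces an isomorphism $A_{n,i}\to J_n$ over $K$. Multiply the induced map on $\Sha[p^\infty]$ by the unit $(\pi/(1-\zeta))^i$. The resulting isomorphism $\alpha$ satisfies $\sigma\alpha=\omega(\sigma)^i\alpha\sigma$ for $\sigma\in\Delta$.
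\end{proof}

For integers $a\leq b$, define the graded modules
\[I[a,b]=\pi^a\sO/\pi^{b+1}\sO\qquad\text{and}\qquad P[a,b]=I[a,b]\oplus I[-b,-a].\]
The group $I[a,b]^{(j)}$ is cyclic of order $p^c$, where $c$ is the number of integers in $[a,b]$ congruent to $j$ modulo $p-1$. The two intervals in $P[a,b]$ have the same length, so each group $P[a,b]^{(j)}$ is balanced.

\begin{prop}\label{necessity}
The quotient $X$ of $\Sha(J_n/K)[p^\infty]$ by its maximal divisible subgroup is a direct sum of modules $P[a,b]$. In particular, if $\Sha(A_{n,i})[p^\infty]$ is finite, then it is balanced.
\end{prop}

\begin{proof}
The Cassels-Tate pairing on the finite group $X$ is perfect and, since $p$ is odd, alternating \cite{Flach,PS}. It is $\Delta$-invariant and satisfies $\langle\pi x,y\rangle=-\langle x,\pi y\rangle$.

If $x$ is homogeneous, then $\sO x$ is isotropic. Indeed, $\langle\pi^kx,x\rangle$ vanishes for odd $k$ by $\Delta$-invariance, and for even $k$ it equals $\pm\langle\pi^{k/2}x,\pi^{k/2}x\rangle=0$.

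Suppose $X\neq0$, and let $\ell$ be minimal with $\pi^\ell X=0$. Choose homogeneous $x$ and $y$ with $\langle\pi^{\ell-1}x,y\rangle\neq0$. Then $\sO x$ and $\sO y$ are isotropic and pair perfectly with each other, so $\sO x\oplus\sO y$ is an orthogonal direct summand of $X$. If $x$ has degree $a$, then $y$ has degree $-(a+\ell-1)$, and this summand is $P[a,a+\ell-1]$. The first claim follows by induction, and the second by Lemma \ref{pieces}.
\end{proof}

For a finite direct sum $X$ of modules $P[a,b]$, put
\[s_X(j)=\ord_p\#X^{(j)}\qquad\text{and}\qquad r_X(j)=\dim_{\F_p}X[\pi]^{(j)}.\]
The map $\pi\colon X^{(j)}\to X^{(j+1)}$ has kernel of dimension $r_X(j)$ and cokernel of dimension $r_X(-1-j)$, so
\begin{equation}\label{E:sr}
s_X(j)-s_X(j+1)=r_X(j)-r_X(-1-j).
\end{equation}

\section{Selmer ratios and the first descent}\label{sec:ratios}

From now on we take $n=-t^2$ and write $J(t)=J_{-t^2}$. This has good reduction outside $2pt$. Let $\chi$ be the quadratic character of $\Q(\sqrt{-1})$. The group $J(t)[1-\zeta]$ is generated by the class of $(0,t\sqrt{-1})-\infty$, and we use this generator to identify it with $M=\F_p(\chi)$. In particular $J(t)(K)[p]=0$. Put $M_j=\F_p(\chi\omega^{-j})$, so that $\cH^1(K,M)^{(j)}=\cH^1(\Q,M_j)$.

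We use local duality and Poitou-Tate duality as in \cite[Ch.~I]{Milne} and \cite[Ch.~VII--VIII]{NSW}. We also use the Greenberg-Wiles formula \cite[(8.7.9)]{NSW}. It says that if $D$ is a finite Galois module over a number field $F$, with Cartier dual $D^*$, and $\Sel(D)$ and $\Sel(D^*)$ are cut out by local conditions $L_v$ (almost all unramified) and their annihilators, then
\begin{equation}\label{E:GW}
\frac{\#\Sel(D)}{\#\Sel(D^*)}=\frac{\#\cH^0(F,D)}{\#\cH^0(F,D^*)}\prod_v\frac{\#L_v}{\#\cH^0(F_v,D)}.
\end{equation}

\subsection{Kummer twists}

Let $D$ be a $G_\Q$-module with a Galois-equivariant action of $\mu_p$, and let $s\in\Q^\times$. The \emph{twist of $D$ by $s$} is its contracted product with the $\mu_p$-torsor of $p$-th roots of $s$. A choice of root $\varrho$ identifies the twist with $D$, with $\sigma$ now acting as $\kappa(\sigma)\sigma$, where $\kappa(\sigma)=\sigma(\varrho)/\varrho$. If $s$ has a $p$-th root in $\Q_v$, then the twist is isomorphic to $D$ over $\Q_v$. If moreover $\mu_p(\Q_v)=1$, then the root is unique and the isomorphism is canonical.

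The maps $(x,y)\mapsto(\varrho x,uy)$ with $\varrho^p=u^2$ show that $J(tu)$ is the twist of $J(t)$ by $u^2$. They induce the identity on $M$.

\begin{lemma}\label{independence}
Let $F\supset K(\sqrt{-1})$ be a finite Galois extension of $\Q$, and suppose that $\Gal(F/\Q)$ has a central element $c$ with $\chi(c)=-1$ and $\omega(c)=1$. Let $\xi_a\colon G_\Q\to M_{j_a}$ be finitely many cocycles whose classes in $\bigoplus_j\cH^1(\Q,M_j)$ are linearly independent. Then the homomorphism $(\xi_a)_a\colon G_F\to\bigoplus_aM_{j_a}$ is surjective.
\end{lemma}

\begin{proof}
The image is a $G_\Q$-submodule, and the $M_j$ are pairwise non-isomorphic and one-dimensional. If the image were proper, then for some $j$ a non-trivial combination of the $\xi_a$ with $j_a=j$ would vanish on $G_F$. Its class would lie in $\cH^1(\Gal(F/\Q),M_j)$. This group is zero, because $c$ is central and acts as $-1$.
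\end{proof}

\subsection{Selmer ratios}

Let $S_j(t)\subset\cH^1(\Q,M_j)$ be the degree $j$ part of $\Sel_{1-\zeta}(J(t)/K)$. It is cut out by local conditions $L_{v,j}(t)\subset\cH^1(\Q_v,M_j)$, namely the degree $j$ parts of the Kummer images over $K\otimes\Q_v$. The isogeny $1-\zeta$ is its own dual up to a unit. So over each completion of $K$ its Kummer image is its own annihilator, and $L_{v,-1-j}(t)$ is the annihilator of $L_{v,j}(t)$. Define
\[d_j(t)=\dim S_j(t)-\dim S_{-1-j}(t).\]
By \eqref{E:GW},
\begin{equation}\label{E:dj}
d_j(t)=\sum_{v\leq\infty}\bigl(\dim L_{v,j}(t)-\dim\cH^0(\Q_v,M_j)\bigr).
\end{equation}
Thus $p^{d_j(t)}$ is the Selmer ratio of the $p$-isogeny $A_{-t^2,j}\to A_{-t^2,j+1}$.

\begin{defn}
A positive squarefree integer is \emph{admissible} if each of its prime factors $q$ is odd and satisfies $q\not\equiv1\pmod p$ and $q^{p-1}\equiv1\pmod{p^2}$.
\end{defn}

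For a prime $q\nmid2p$, put $f_q(j)=1$ if $\chi(q)=\omega(q)^j$, and $f_q(j)=0$ otherwise.

\begin{lemma}\label{local}
Suppose $q$ is prime and $tq$ is admissible. Then $L_{v,j}(tq)=L_{v,j}(t)$ for all $v\neq q$, and $\dim L_{q,j}(tq)=f_q(j+1)$. Consequently
\[d_j(tq)=d_j(t)+f_q(j+1)-f_q(j).\]
If $f_q(j)=1$, then $S_j(tq)$ is the kernel of the map $S_j(t)\to M_j$ given by evaluation at a Frobenius element at $q$.
\end{lemma}

\begin{proof}
If $v\mid2pt\infty$, then $q$ is a $p$-th power in $\Q_v$, so $J(tq)\simeq J(t)$ over $\Q_v$. At the other places $v\neq q$, both conditions are the unramified one.

Let $\fv$ be a prime of $K$ above $q$. Inertia at $\fv$ acts on $J(tq)[p^\infty]$ through $\mu_p$, and non-trivially. Hence $J(tq)(K_\fv)[p^\infty]=\cH^0(K_\fv,M)$, and each non-zero point of this group has a ramified Kummer class. The Kummer image therefore maps isomorphically onto the quotient of $\cH^1(K_\fv,M)$ by its unramified subgroup. In degree $j$, the unramified subgroup has dimension $\dim\cH^0(\Q_q,M_j)=f_q(j)$, and the quotient has dimension $f_q(j+1)$. With \eqref{E:dj}, this gives both formulas.

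If $f_q(j)=1$, then $f_q(j+1)=0$, since $\omega(q)\neq1$. So the condition at $q$ changes from the unramified subgroup to zero.
\end{proof}

\begin{lemma}\label{profile}
There is a function $b\colon\Z/(p-1)\Z\to\Z_{\geq0}$ with $b(-j)=b(j)$ and $b(j)-b(j+1)=d_j(1)$ for all $j$, and an index $1\leq i\leq g-1$ with $b(i)\leq1$.
\end{lemma}

\begin{proof}
Since $d_{-1-j}=-d_j$, the $d_j(1)$ sum to zero. So there is a unique function $b$ with these differences and with minimum $0$, and the same identity shows that it is even.

We claim that $|d_j(1)|\leq1$. We may assume that $j$ is even. In \eqref{E:dj} the term at $\infty$ is then zero, because complex conjugation acts on $M_j$ as $-1$. The term at $2$ is zero, because $\chi$ is ramified there. At $p$ we have $\cH^0(\Q_p,M_{-1-j})=0$, since $\omega^{1+j}$ is ramified and $\chi$ is not. The local Euler characteristic formula gives $\dim\cH^1(\Q_p,M_j)=1+\dim\cH^0(\Q_p,M_j)$, so the term at $p$ lies in $\{-1,0,1\}$.

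Now choose $j$ with $b(j)=0$. Then $b(j+1)\leq1$. As $g\geq2$, one of $j$ and $j+1$ lies outside $\{0,g\}$, and we take $i$ to be this class or its negative.
\end{proof}

\subsection{Prescribing the first descent}

The Selmer ratios are the only constraint on the dimensions of the $S_j$.

\begin{prop}\label{first descent}
Let $t_0$ be admissible, and let $r_j\geq0$ be integers with $r_j-r_{-1-j}=d_j(t_0)$ for all $j\in\Z/(p-1)\Z$. Then there is an admissible $t_1$ with $\dim S_j(t_1)=r_j$ for all $j$.
\end{prop}

\begin{proof}
We multiply $t_0$ by primes $q\equiv-1\pmod{p^2}$. For these, $f_q(j)=1$ exactly when $\chi(q)=(-1)^j$. Apply Lemma \ref{independence} with $F=\Q(\mu_{4p^2})$, together with the Chebotarev density theorem. For either value of $\chi(q)$, we can choose $q$ so that evaluation at a Frobenius element is a prescribed linear form on $S_j$, simultaneously for all $j$ with $\chi(q)=(-1)^j$.

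Let $h$ be an integer larger than all $r_j$ and all $\dim S_j(t_0)$. First use $h$ primes with $\chi(q)=1$ to make $S_j$ vanish for every even $j$. By Lemma \ref{local}, for odd $j$ we now have
\[\dim S_j=d_j(t_0)+h=r_j+(h-r_{-1-j}).\]
Next use $h$ primes with $\chi(q)=-1$, chosen so that for each odd $j$ they impose exactly $h-r_{-1-j}$ independent conditions. Then $\dim S_j=r_j$ for odd $j$. Each $d_j$ has returned to the value $d_j(t_0)$, so the same holds for even $j$.
\end{proof}

\section{Kummer twists and elements of large order in $\Sha$}\label{sec:sha}

Theorems \ref{jacobian} and \ref{classification} come from the following more precise result.

\begin{thm}\label{modules}
Let $t_0$ be admissible, and let $X$ be a finite direct sum of modules $P[a,b]$ with
\[s_X(j)-s_X(j+1)=d_j(t_0)\quad\text{for all }j.\]
Then there are infinitely many squarefree $t$ such that $J(t)(K)$ is finite and $\Sha(J(t)/K)[p^\infty]\simeq X$ as graded modules.
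\end{thm}

We first explain how the theorems of the introduction follow.

\begin{proof}[Proof of Theorems $\ref{jacobian}$ and $\ref{classification}$]
Let $b$ and $i$ be as in Lemma \ref{profile}. If $q$ is a primitive root modulo $p$, then $f_q$ is the indicator function of $0$ when $\chi(q)=1$, and of $g$ when $\chi(q)=-1$. There are infinitely many admissible primes of each kind. Given $c\geq0$, let $t_0$ be a product of $b(0)+c$ primes of the first kind and $b(g)+c$ of the second. By Lemma \ref{local}, the hypothesis of Theorem \ref{modules} holds for $X$ as soon as there is a constant $C$ with
\begin{equation}\label{E:target}
s_X(0)=s_X(g)=C,\qquad s_X(j)=C+b(j)+c\quad(j\neq0,g).
\end{equation}

For Theorem \ref{jacobian}, write $H=\bigoplus_k\Z/p^{a_k}\Z$ with $a_k\geq1$, and take
\[X=\bigoplus_kP[1,a_k(p-1)]\ \oplus\ \bigoplus_{j=1}^{g-1}P[j,j]^{b(j)}.\]
Then \eqref{E:target} holds with $c=0$ and $C=2\sum a_k$, and $X^{(0)}\simeq H\times H$. Now apply Theorem \ref{modules} and Lemma \ref{pieces}.

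In Theorem \ref{classification}, it is clear that (3) implies (2), and (2) implies (1) by Proposition \ref{necessity}. So suppose $H$ is balanced, with $u$ summands of the form $\Z/p^a\Z\times\Z/p^{a+1}\Z$. If $u=0$, then (3) is Theorem \ref{jacobian}. Otherwise $c=u-b(i)$ is non-negative. Let $X$ be the direct sum of
\begin{itemize}
\item $P[1,a(p-1)]$ for each non-trivial summand $\Z/p^a\Z\times\Z/p^a\Z$;
\item $P[i,i+a(p-1)]$ for each summand $\Z/p^a\Z\times\Z/p^{a+1}\Z$;
\item $b(j)+c$ copies of $P[j,j]$ for each $1\leq j\leq g-1$ with $j\neq i$.
\end{itemize}
A module of either of the first two kinds contributes $2a$ to every $s_X(j)$, and one of the second kind contributes an extra $1$ at $j=\pm i$. So \eqref{E:target} holds. Since $i\not\equiv-i\pmod{p-1}$, we have $X^{(i)}\simeq H$, and (3) follows as before.
\end{proof}

\subsection{Auxiliary primes}

We now begin the proof of Theorem \ref{modules}. By \eqref{E:sr} and Proposition \ref{first descent}, we may fix an admissible $t_1$ with $\dim S_j(t_1)=r_X(j)$ for all $j$. Fix $e\geq1$ such that $m=e(p-1)$ satisfies $\pi^{m-1}X=0$, and put
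\[R=\sO/p^e\sO=\sO/\pi^m\sO,\qquad N=J(t_1)[p^e].\]
Then $N$ is a free $R$-module of rank one, and $N[\pi]=M$. Let $\Sigma_0$ be the set of places of $\Q$ dividing $2pt_1\infty$.

The group $G_K$ acts on $N$ by a character congruent to $\chi$ modulo $\pi$, so some element of $G_K$ acts as $-1$. Thus Lemma \ref{independence} applies to $F=\Q(N)$. Complex conjugation and its product with $-1$ are involutions in $\Gal(F/\Q)$, and each $M_j$ is fixed by one of them. So there is a finite set $\Sigma$ of primes outside $\Sigma_0$ with the following two properties.
\begin{itemize}
\item Each $\ell\in\Sigma$ satisfies $\ell\equiv-1\pmod p$ and has Frobenius of order $2$ in $\Gal(F/\Q)$.
\item $\Sel_{1-\zeta}(J(t_1)/K)$ injects into $\bigoplus_{\fv\mid\Sigma}\cH^1(K_\fv,M)$.
\end{itemize}
Note that $\mu_p(\Q_v)=1$ for every $v\in\Sigma_0\cup\Sigma$.

For $\fv\mid\Sigma$, the group $G_{K_\fv}$ acts trivially on $N$, and hence on $\mu_{p^e}$. Therefore the graded module
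\[V=\bigoplus_{\fv\mid\Sigma}\cH^1(K_\fv,N)\]
is free over $R$, of rank $2\nu$ say. Its unramified part $U$ is free of rank $\nu$, and $V[\pi]=\bigoplus\cH^1(K_\fv,M)$. The Weil pairing and the sum of the local invariants give a perfect symmetric $\Delta$-invariant pairing $(\ ,\ )\colon V\times V\to\Z/p^e\Z$. It satisfies $(ax,y)=(x,\bar ay)$, and $U$ is its own annihilator.

Let $\lambda\colon R\to\Z/p^e\Z$ be the coefficient of $\pi^{p-2}$ in the basis $1,\pi,\ldots,\pi^{p-2}$. The form $\lambda(aa')$ on $R$ is perfect, so we can define $h\colon V\times V\to R$ by
\[\lambda(a\,h(x,y))=(ax,y)\quad\text{for all }a\in R.\]
Then $h$ is perfect, linear in $x$ and conjugate-linear in $y$. Since $\lambda(\bar a)=-\lambda(a)$, we have $h(y,x)=-\overline{h(x,y)}$. For homogeneous $x$ and $y$, the element $h(x,y)$ has degree $\deg x+\deg y-1$.

\subsection{A Hermitian matrix}

\begin{defn}
A prime $q$ is \emph{silent} if $q\equiv1\pmod{p^2}$ and $q\equiv3\pmod4$.
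\end{defn}

A silent prime $q$ has a unique $p$-th root in $\Q_v$ for each $v\in\Sigma_0\cup\Sigma$. It splits completely in $K$, and Frobenius at $q$ acts as $-1$ on $M$ and on $M^*$. Hence
\begin{equation}\label{E:silent}
\cH^k(\Q_q,D)=0\quad\text{for all }k,
\end{equation}
whenever $D$ is a finite $G_{\Q_q}$-module whose composition factors are all isomorphic to $M$.

Let $w$ be a product of distinct silent primes, and put $N_w=J(t_1w)[p^e]$. Over $\Q_v$, for $v\in\Sigma_0\cup\Sigma$, we have a canonical isomorphism $J(t_1w)\simeq J(t_1)$. Let $\sL(w)\subset\cH^1(K,N_w)$ be the group of classes that satisfy the Selmer condition at all places not above $\Sigma$. Localization gives a map of graded modules $\sL(w)\to V$.

\begin{lemma}\label{lagrangian}
This map identifies $\sL(w)$ with a free isotropic submodule of $V$ of rank $\nu$, whose image in $V/\pi V$ does not depend on $w$. Moreover $\Sel_{p^e}(J(t_1w)/K)=\sL(w)\cap U$.
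\end{lemma}

\begin{proof}
As $\cH^0(K,M)=0$, we have $\cH^1(K,N_w)[\pi]=\cH^1(K,M)$. So $\sL(w)[\pi]$ is the $(1-\zeta)$-Selmer group with the conditions above $\Sigma$ removed. By \eqref{E:silent} and the local isomorphisms, this group does not depend on $w$. It injects into $V[\pi]$ by the choice of $\Sigma$, so $\sL(w)$ injects into $V$.

By Poitou-Tate duality, $\sL(w)$ is its own annihilator in $V$, so it has order $(\#R)^\nu$. The same duality for $M$ gives $\dim\sL(w)[\pi]=\nu$. Hence $\sL(w)$ is free of rank $\nu$. Under the isomorphism $\pi^{m-1}\colon V/\pi V\to V[\pi]$, its image in $V/\pi V$ corresponds to $\sL(w)[\pi]$. The last claim holds because the Selmer condition above $\Sigma$ is the unramified one.
\end{proof}

Write $\bar\sL$ and $\bar U$ for the images of $\sL(w)$ and $U$ in $V/\pi V$. Multiplication by $\pi^{m-1}$ identifies $\bar\sL\cap\bar U$ with $\Sel_{1-\zeta}(J(t_1)/K)$. Let $r$ be its dimension.

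\begin{lemma}\label{basis}
There is a homogeneous basis $x_1,\ldots,x_\nu,y_1,\ldots,y_\nu$ of $V$ with
\[h(x_a,x_b)=h(y_a,y_b)=0,\qquad h(y_a,x_b)=\delta_{ab},\]
such that the $x_a$ reduce to a basis of $\bar\sL$, and $U$ is spanned by $x_1,\ldots,x_r,y_{r+1},\ldots,y_\nu$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis $u_1,\ldots,u_\nu$ of $U$ whose first $r$ members reduce to a basis of $\bar\sL\cap\bar U$. Choose homogeneous $v_a\in V$ with $h(v_a,u_b)=\delta_{ab}$. For $a>r$, the reduction of $v_a$ lies in $(\bar\sL\cap\bar U)^\perp=\bar\sL+\bar U$, so after changing $v_a$ by an element of $U$ we may assume that it lies in $\bar\sL$. Now replace each $v_a$ by $v_a+\frac12\sum_bh(v_a,v_b)u_b$. This preserves the stated properties and makes the span of the $v_a$ isotropic. Take $(x_a,y_a)=(u_a,v_a)$ for $a\leq r$, and $(x_a,y_a)=(v_a,-u_a)$ for $a>r$.
\end{proof}

Let $j_a$ be the degree of $\pi^{m-1}x_a$. Then $x_a$ has degree $j_a+1$ and $y_a$ has degree $-j_a$. By Lemma \ref{lagrangian}, the module $\sL(w)$ has a unique basis of the form
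\[x_a+\sum_b\Theta_{ab}(w)\,y_b\qquad(1\leq a\leq\nu).\]
Since $\sL(w)$ is graded and isotropic, the matrix $\Theta(w)$ lies in the finite additive group
\[\sT=\bigl\{\Theta\in\mathrm{Mat}_\nu(\pi R):\ \Theta_{ba}=\overline{\Theta_{ab}}\ \text{ and }\ \Theta_{ab}\in R^{(j_a+j_b+1)}\bigr\}.\]
Diagonal entries have odd degree and are fixed by conjugation, so they vanish. An element of $\sT$ is thus given by its entries with $a<b$, which may be chosen independently.

\begin{prop}\label{surjective}
Every element of $\sT$ equals $\Theta(w)$ for infinitely many products $w$ of distinct silent primes.
\end{prop}

This is proved in the next section.

\begin{proof}[Proof of Theorem $\ref{modules}$]
The degrees $j_1,\ldots,j_r$ are those of a homogeneous basis of $\Sel_{1-\zeta}(J(t_1)/K)$, and hence those of a homogeneous basis of $X[\pi]$. So we can split $\{1,\ldots,r\}$ into pairs $\{a,b\}$, one for each summand $P[\alpha,\beta]$ of $X$, with $j_a\equiv\beta$ and $j_b\equiv-\alpha$. Let $\Theta\in\sT$ have $\Theta_{ab}=\overline{\Theta_{ba}}=\pi^{\beta-\alpha+1}$ for these pairs, and all other entries zero.

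Suppose $\Theta(w)=\Theta$, and put $t=t_1w$. By Lemmas \ref{lagrangian} and \ref{basis},
\[\Sel_{p^e}(J(t)/K)\simeq\Bigl\{\sum_{a\leq r}c_ax_a:\ \sum_{a\leq r}c_a\Theta_{ab}=0\text{ for all }b\leq r\Bigr\}\simeq X.\]
Since $J(t)(K)[p]=0$, the left side is $\Sel_{p^\infty}(J(t)/K)[\pi^m]$. It is killed by $\pi^{m-1}$, so it is all of $\Sel_{p^\infty}(J(t)/K)$. Hence $J(t)(K)$ is finite and $\Sha(J(t)/K)[p^\infty]\simeq X$. Proposition \ref{surjective} supplies infinitely many such $w$.
\end{proof}

\section{Equidistribution over cubes of twists}\label{sec:equi}

In this section we prove Proposition \ref{surjective}. Fix $1\leq k<m$, distinct silent primes $q_1,q_1',\ldots,q_k,q_k'$, and a product $w_0$ of further distinct silent primes. For $I\subset\{1,\ldots,k\}$, put
\[w_I=w_0\prod_{i\in I}q_i'\prod_{i\notin I}q_i.\]
Put $s_i=(q_i'/q_i)^2$, so that $N_{w_I}$ is the twist of $N_{w_\emptyset}$ by $\prod_{i\in I}s_i$.

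\subsection{Interpolating a cube}

Consider the ring
\[\Lambda=R[u_1,\ldots,u_k]/\bigl((u_i-1)(u_i-\zeta):1\leq i\leq k\bigr).\]
It is free over $R$ on the squarefree monomials in the elements $\eps_i=u_i-1$, and $u_i^p=1$. We extend the action of $\Delta$ on $R$ to $\Lambda$ by requiring each map $\mu_p\to\Lambda^\times$, $\zeta\mapsto u_i$, to be equivariant. Let $N_\Lambda$ be the $G_\Q$-module obtained from $N_{w_\emptyset}\otimes_R\Lambda$ by twisting by $s_1,\ldots,s_k$, where the $i$-th copy of $\mu_p$ acts through $u_i$. Setting $u_i=\zeta$ for $i\in I$ and $u_i=1$ for $i\notin I$ specializes $N_\Lambda$ to $N_{w_I}$.

For $\fv$ above $\Sigma_0\cup\Sigma$ we have canonically $\cH^1(K_\fv,N_\Lambda)=\cH^1(K_\fv,N)\otimes_R\Lambda$. For $\fv$ above $\Sigma_0$, let $L_\fv\subset\cH^1(K_\fv,N)$ be the Kummer image. Let $\sL_\Lambda\subset\cH^1(K,N_\Lambda)$ be the group of classes that lie in $L_\fv\otimes\Lambda$ above $\Sigma_0$ and are unramified outside $\Sigma_0\cup\Sigma$. At silent primes this is no condition, by \eqref{E:silent}.

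\begin{lemma}\label{interpolation}
Localization at $\Sigma$, followed by projection along the $y_b$, is a $\Delta$-equivariant isomorphism $\sL_\Lambda\to\bigoplus_a\Lambda x_a$.
\end{lemma}

\begin{proof}
Equivariance is clear. The ring $\Lambda$ has a filtration by ideals whose successive quotients are its $2^k$ specializations to $R$. This filtration splits over $R$. The induced filtration of $N_\Lambda$, whose successive quotients over $K$ are the $N_{w_I}$, therefore splits over each $K_\fv$ above $\Sigma_0\cup\Sigma$, compatibly with the local conditions.

Suppose a class in the kernel comes from one step of the filtration. Its image in the corresponding $\cH^1(K,N_{w_I})$ lies in $\sL(w_I)$ and localizes into the span of the $y_b$, so it is zero. The class therefore comes from the next step. By induction, the map is injective.

For surjectivity we apply \eqref{E:GW}. The global $\cH^0$ terms are trivial, and each local factor for $\sL_\Lambda$ is the $2^k$-th power of the one for $\sL(1)$. The Selmer group dual to $\sL(1)$ is the kernel of $\sL(1)\to V$, which is zero, so the local factors for $\sL(1)$ have product $(\#R)^\nu$. Hence $\#\sL_\Lambda\geq(\#\Lambda)^\nu$.
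\end{proof}

Let $\Xi_a\in\sL_\Lambda$ be the preimage of $x_a$. It is homogeneous of degree $j_a+1$, and its localization is $x_a+\sum_b\Theta^\Lambda_{ab}y_b$ for a matrix $\Theta^\Lambda$ over $\Lambda$ that specializes to each $\Theta(w_I)$. Let $\theta_{ab}\in\F_p$ be the reduction modulo $\pi$ of the coefficient of $\eps_1\cdots\eps_k$ in $\Theta^\Lambda_{ab}$. The alternating sum of the specializations kills every other squarefree monomial, so
\begin{equation}\label{E:cube}
\sum_I(-1)^{\#I}\,\Theta_{ab}(w_I)\equiv(1-\zeta)^k\,\theta_{ab}\pmod{\pi^{k+1}}.
\end{equation}

\subsection{A reciprocity law}

Let $E_k$ be the set of pairs $(a,b)$ with $a<b$ and $j_a+j_b+1\equiv k\pmod{p-1}$.

\begin{prop}\label{reciprocity}
Fix $q_1,q_1',\ldots,q_{k-1},q_{k-1}'$ and a non-zero vector $(c_{ab})\in\F_p^{E_k}$. There is a function $\Phi$ from the remaining silent primes to $\F_p$, taking each value with relative density $1/p$, such that
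\[\sum_{(a,b)\in E_k}c_{ab}\,\theta_{ab}=\Phi(q_k')-\Phi(q_k)\]
for all choices of $q_k$, $q_k'$ and $w_0$.
\end{prop}

\begin{proof}
All sums over $a,b$ below run over $E_k$. Let $Z$ consist of $\Sigma_0\cup\Sigma$ and the primes $q_i,q_i'$ with $i<k$. Let $G_Z$ be the Galois group of the maximal extension of $\Q$ unramified outside $Z$.

\emph{Step 1: reduction modulo $\pi$.} Put $B=\F_p[\eps_1,\ldots,\eps_{k-1}]/(\eps_1^2,\ldots,\eps_{k-1}^2)$, so that $\Lambda/\pi\Lambda=B\oplus B\eps_k$. The group $\Delta$ acts on each $\eps_i$ through $\omega$. Let $D$ be the twist of $M\otimes B$ by $s_1,\ldots,s_{k-1}$, and put $D_a=D\otimes\omega^{-j_a}$. Choose a $p$-th root $\varrho$ of $s_k$, with cocycle $\kappa\colon G_\Q\to\mu_p$. Identifying $\eps_k$ with $\zeta\in\mu_p$, we have $N_\Lambda[\pi]=D\oplus(\mu_p\otimes D)$, with action
\[\sigma(f,f')=(\sigma f,\ \sigma f'+\kappa(\sigma)\otimes\sigma f).\]

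The image of $\Xi_a$ under $\pi^{m-1}\colon N_\Lambda\to N_\Lambda[\pi]$ has degree $j_a$. It is therefore the restriction of a class in $\cH^1(\Q,N_\Lambda[\pi]\otimes\omega^{-j_a})$. Represent this class by a cocycle $(\xi_a,\xi_a')$, with values in $D_a\oplus(\mu_p\otimes D_a)$. The cocycle condition says that
\begin{equation}\label{E:lift}
d\xi_a=0,\qquad d\xi_a'=-\kappa\cup\xi_a.
\end{equation}
By \eqref{E:silent}, the cocycle $\xi_a$ factors through $G_Z$, and $\xi_a'$ factors through $G_{Z\cup\{q_k,q_k'\}}$.

Above $\Sigma_0$, the class of $\xi_a$ lies in the tensor product of $B$ with the Kummer image for $1-\zeta$. Above $\Sigma$, its projection along the $\pi^{m-1}y_b$ is $\pi^{m-1}x_a$. These properties determine the class, by the injectivity argument of Lemma \ref{interpolation} applied to a composition series of $B$. So we may fix the cocycles $\xi_a$ independently of $q_k,q_k'$ and $w_0$.

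\emph{Step 2: a cup product.} Let $f\mapsto f^*$ be the involution of $B$ with $\eps_i^*=-\eps_i$. For $f,f'\in B$, let $\langle f,f'\rangle$ be the coefficient of $\eps_1\cdots\eps_{k-1}$ in $f\cdot(f')^*$. This pairing is unchanged when both arguments are multiplied by $u_i$, so it passes to the twist and gives an equivariant pairing $D\times D\to\F_p(\omega^{k-1})$. For $(a,b)\in E_k$ we get an equivariant pairing $D_a\times D_b\to\F_p$. Using it, form the $2$-cocycle
\[\beta=\sum c_{ab}\,\xi_a\cup\xi_b\]
on $G_Z$, with values in $\F_p$.

Its class is locally trivial at every $v\in Z$. Indeed, for $v\in\Sigma_0\cup\Sigma$ we have $\cH^2(\Q_v,\F_p)=0$, because $\mu_p(\Q_v)=1$. At the other $v\in Z$, the $\xi_a$ are coboundaries by \eqref{E:silent}. By Poitou-Tate duality, the locally trivial classes in $\cH^2(G_Z,\F_p)$ are dual to those in $\cH^1(G_Z,\mu_p)$. The latter are represented by $Z$-units of $\Q$ whose valuations are all divisible by $p$, so they vanish. Hence $\beta=dz$ for a continuous cochain $z\colon G_Z\to\F_p$.

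Let $v$ be any silent prime. By \eqref{E:silent}, on a decomposition group $G_v$ we have $\xi_a=d\eta_a$ for a unique $\eta_a\in D_a$. Then
\[z_v=z|_{G_v}-\sum c_{ab}\,\eta_a\cup\xi_b\]
is a homomorphism $G_v\to\F_p$. It is unramified if $v\notin Z$. By adding to $z$ Dirichlet characters of order dividing $p$ and conductor dividing $\prod_{i<k}q_iq_i'$, we arrange that $z_v$ is also unramified for the silent primes $v\in Z$. We fix this $z$, and write $\Psi(v)$ for the value of $z_v$ at Frobenius.

\emph{Step 3: a Brauer class.} By \eqref{E:lift}, the cochain
\[\Omega=\sum c_{ab}\,\xi_a'\cup\xi_b-\kappa\cup z\]
satisfies $d\Omega=-\kappa\cup\beta+\kappa\cup dz=0$. It defines a class in $\cH^2(\Q,\mu_p)$, whose local invariants sum to zero. We view the invariants as elements of $\F_p$. They vanish outside $Z\cup\{q_k,q_k'\}$, where $\Omega$ is unramified.

At a silent prime $v$, we can write
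\[\Omega|_{G_v}=\sum c_{ab}\,(\xi_a'-\kappa\cup\eta_a)\cup\xi_b-\kappa\cup z_v.\]
Here $\xi_a'-\kappa\cup\eta_a$ is a cocycle and $\xi_b$ is a coboundary. Since $z_v$ is unramified, $\inv_v\Omega=\pm\ord_v(s_k)\Psi(v)$, with a sign that does not depend on $v$. So the silent primes contribute $\pm2(\Psi(q_k')-\Psi(q_k))$ in total.

At $v\in\Sigma_0\cup\Sigma$, choose a decomposition group that fixes $\varrho$. This is possible because $s_k$ is a $p$-th power in $\Q_v$ and its $p$-th roots are conjugate over $\Q$. On this group $\kappa=0$, so $\Omega=\sum c_{ab}\,\xi_a'\cup\xi_b$. Moreover $\xi_a'$ is a cocycle there, and it represents the $\eps_k$-component of the localization of $\pi^{m-1}\Xi_a$. As $[K:\Q]$ is prime to $p$, we may compute over $K$, at the cost of a fixed non-zero factor. For $v\in\Sigma_0$ the invariant is zero, since the Kummer image for $1-\zeta$ is isotropic.

It remains to treat $\Sigma$. Any non-zero pairing $M\times M\to\mu_p$ is proportional to the one that sends $(\pi^{m-1}f,f')$ to the Weil pairing of $f\in N$ with $f'\in M$. So the sum of the local pairings of $\pi^{m-1}x$ and $\pi^{m-1}y$ in $V[\pi]$ is proportional to $(x,\pi^{m-1}y)$, and hence to $h(x,y)$ modulo $\pi$, with fixed non-zero constants. Now $\xi_a'$ localizes to $\sum_l\Theta'_{al}\,\pi^{m-1}y_l$, where $\Theta'_{al}\in B$ is the coefficient of $\eps_k$ in $\Theta^\Lambda_{al}$ modulo $\pi$. The class $\xi_b$ localizes to $\pi^{m-1}x_b$ plus a $B$-linear combination of the $\pi^{m-1}y_l$. By Lemma \ref{basis}, the invariants of $\xi_a'\cup\xi_b$ above $\Sigma$ sum to a fixed non-zero multiple of $\langle\Theta'_{ab},1\rangle=\theta_{ab}$.

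This proves the stated formula, with $\Phi$ a non-zero multiple of $\Psi$.

\emph{Step 4: equidistribution.} Let $\mathcal C$ be the set of $\varphi\in G_Z$ that fix $\mu_{p^2}$ and have $\chi(\varphi)=-1$. The silent primes $q\notin Z$ are those whose Frobenius elements $\varphi$ lie in $\mathcal C$, and for these
\[\Psi(q)=z(\varphi)-\sum c_{ab}\bigl\langle(\varphi-1)^{-1}\xi_a(\varphi),\ \xi_b(\varphi)\bigr\rangle.\]
The right side is a locally constant function on $\mathcal C$, which we also call $\Psi$. By Step 3, its value at a Frobenius element is a local invariant, so it does not depend on the chosen decomposition group. Thus $\Psi$ is a class function.

Let $F=\Q(\mu_{4p^2},s_1^{1/p},\ldots,s_{k-1}^{1/p})$. Suppose we can find $\gamma\in G_F$ with $\xi_a(\gamma)=0$ for all $a$ and $z(\gamma)\neq0$. Then $\xi_a(\varphi\gamma)=\xi_a(\varphi)$ and $\beta(\varphi,\gamma)=0$, so $\Psi(\varphi\gamma)=\Psi(\varphi)+z(\gamma)$. The fibers of $\Psi$ then have equal Haar measure, and the Chebotarev density theorem finishes the proof.

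To find $\gamma$, we first show that the homomorphism
\[(\xi_a)_a\colon G_F\longrightarrow\bigoplus_{a=1}^{\nu}D_a\simeq B^\nu\]
is surjective. Its image is $G_\Q$-stable. The $s_i$ are independent modulo $p$-th powers in $K(\sqrt{-1})$, so for each $i<k$ some element of $G_\Q$ acts on $B^\nu$ as $1+\eps_i$. The image is therefore a $B$-submodule. Modulo the $\eps_i$, the classes of the $\xi_a$ form a basis of $\sL(1)[\pi]$. So surjectivity follows from Lemma \ref{independence} and Nakayama's lemma.

Now pick $(a,b)\in E_k$ with $c_{ab}\neq0$. Choose $\gamma_1,\gamma_2\in G_F$ with $\xi_a(\gamma_1)=1$ and $\xi_b(\gamma_2)=\eps_1\cdots\eps_{k-1}$, and with all other values $\xi_l(\gamma_1)$ and $\xi_l(\gamma_2)$ equal to zero. Then $\beta(\gamma_1,\gamma_2)=\pm c_{ab}$, while $\beta(\gamma_2,\gamma_1)=0$ because $(b,a)\notin E_k$. Define $\gamma$ by $\gamma_1\gamma_2=\gamma_2\gamma_1\gamma$. All the $\xi_l$ vanish at $\gamma$, and $dz=\beta$ gives
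\[z(\gamma)=z(\gamma_1\gamma_2)-z(\gamma_2\gamma_1)=\beta(\gamma_2,\gamma_1)-\beta(\gamma_1,\gamma_2)\neq0.\qedhere\]
\end{proof}

\subsection{Character sums}

We write $\EE$ for an average over a finite set, and fix a non-trivial additive character $\mathbf e$ of $\F_p$.

\begin{proof}[Proof of Proposition $\ref{surjective}$]
Let $0<\delta<1$. We choose pairwise disjoint finite sets $Q_1,\ldots,Q_{m-1}$ of silent primes, one after another, each with at least $1/\delta$ elements. We require that
\begin{equation}\label{E:small}
\bigl|\EE_{q\in Q_k}\,\mathbf e(\Phi(q))\bigr|\leq\delta
\end{equation}
for each of the finitely many functions $\Phi$ that Proposition \ref{reciprocity} attaches to primes $q_i\neq q_i'$ in $Q_i$ $(i<k)$ and a non-zero vector in $\F_p^{E_k}$. It suffices to take for $Q_k$ all silent primes between a fixed lower bound and a sufficiently large upper bound.

Let $\psi$ be a non-trivial character of $\sT$. Let $\sT_k$ be the subgroup of matrices in $\sT$ divisible by $\pi^k$, so that $\sT_1=\sT$ and $\sT_m=0$. Take $k$ maximal such that $\psi$ is non-trivial on $\sT_k$. The quotient $\sT_k/\sT_{k+1}$ is $\F_p^{E_k}$, with coordinates $\Theta_{ab}/(1-\zeta)^k$ modulo $\pi$. So on $\sT_k$, the character $\psi$ is $\mathbf e$ composed with a non-zero linear form $(c_{ab})$ in these coordinates.

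Fix $q_i\in Q_i$ for $i>k$, and let $w_0$ be their product. Applying Cauchy-Schwarz once in each of the first $k$ variables gives
\[\Bigl|\EE_{q_1,\ldots,q_k}\,\psi\bigl(\Theta(w_0q_1\cdots q_k)\bigr)\Bigr|^{2^k}\leq\EE_{q_1,q_1',\ldots,q_k,q_k'}\ \psi\Bigl(\sum_I(-1)^{\#I}\Theta(w_I)\Bigr),\]
where $q_i$ and $q_i'$ run over $Q_i$. The terms with $q_i=q_i'$ for some $i<k$ contribute at most $(k-1)\delta$ in absolute value. By \eqref{E:cube} and Proposition \ref{reciprocity}, every other term equals $\mathbf e(\Phi(q_k')-\Phi(q_k))$; when $q_k=q_k'$, both are $1$. By \eqref{E:small}, these terms contribute at most $\delta^2$. Averaging over $w_0$, we obtain
\[\Bigl|\EE_{q_1,\ldots,q_{m-1}}\,\psi\bigl(\Theta(q_1\cdots q_{m-1})\bigr)\Bigr|\leq(k\delta)^{1/2^k}.\]

For $\delta$ small enough, this is less than $1/\#\sT$ for every non-trivial $\psi$. By Fourier inversion, $\Theta(q_1\cdots q_{m-1})$ then takes every value in $\sT$. The sets $Q_k$ can be chosen to avoid any given finite set of primes, so every value is taken infinitely often.
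\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Take $p=5$. Then $g=2$, and the index in Lemma \ref{profile} must be $i=1$. So our results concern the Jacobian $J$ of the genus two curve $y^2=x^5-t^2$, and its quotient
\[A=J/\langle(0,t\sqrt{-1})-\infty\rangle.\]
Each of the groups $(\Z/5^k\Z)^2$ is $\Sha(J)[5^\infty]$ for infinitely many $t$. Each of the groups
\[\Z/5\Z,\qquad(\Z/5\Z)^3,\qquad\Z/5\Z\times\Z/25\Z,\qquad\Z/5^k\Z\times\Z/5^{k+1}\Z\]
is $\Sha(A)[5^\infty]$ for infinitely many $t$. For instance, $\Z/5\Z\times\Z/25\Z$ arises from $X=P[1,5]$, and for those $t$ we also have $\Sha(J)[5^\infty]\simeq X^{(0)}\simeq(\Z/5\Z)^2$. By contrast, $\Sha(A)[5^\infty]$ is never $\Z/25\Z$ or $\Z/5\Z\times\Z/125\Z$.
\end{example}

\begin{example}
For any $p\geq5$, let $A=A_{n,i}$ satisfy $\Sha(A)[p^\infty]\simeq\Z/p\Z$. For primes $\ell\neq p$ we have $\Sha(A)[\ell^\infty]\simeq\Sha(J_n)[\ell^\infty]$. Since $C_n$ has a rational point, the Cassels-Tate pairing on $\Sha(J_n)$ is alternating \cite{PS}. So if $\Sha(A)$ is finite, its order is $p$ times a square.
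\end{example}

\begin{rmk}
We do not know whether every finite abelian $p$-group is the $p$-primary part of $\Sha(A)$ for some geometrically simple $A/\Q$. By Proposition \ref{necessity}, already $\Z/p^2\Z$ requires abelian varieties other than the $A_{n,i}$.
\end{rmk}

\begin{thebibliography}{BKLPR15}

\bibitem[BKLPR15]{BKLPR}
M.~Bhargava, D.~Kane, H.~W.~Lenstra, B.~Poonen, and E.~Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich-Tate groups of elliptic curves}, Camb. J. Math. \textbf{3} (2015), 275--321.

\bibitem[Cas65]{Cassels}
J.~W.~S.~Cassels, \emph{Arithmetic on curves of genus 1. VIII. On conjectures of Birch and Swinnerton-Dyer}, J. Reine Angew. Math. \textbf{217} (1965), 180--199.

\bibitem[Fla90]{Flach}
M.~Flach, \emph{A generalisation of the Cassels-Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990), 113--127.

\bibitem[FS22]{FS}
E.~V.~Flynn and A.~Shnidman, \emph{Arbitrarily large $p$-torsion in Tate-Shafarevich groups}, with an appendix by T.~Fisher, arXiv:2209.08088.

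\bibitem[Kei14]{Keil}
S.~Keil, \emph{Examples of non-simple abelian surfaces over the rationals with non-square order Tate-Shafarevich group}, J. Number Theory \textbf{144} (2014).

\bibitem[Kon24]{Kon}
A.~Konstantinou, \emph{A note on the order of the Tate-Shafarevich group modulo squares}, arXiv:2404.16785.

\bibitem[KS24]{KS}
P.~Koymans and A.~Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, preprint, 2024.

\bibitem[MR10]{MR}
B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.

\bibitem[McC88]{McCallum}
W.~G.~McCallum, \emph{On the Shafarevich-Tate group of the Jacobian of a quotient of the Fermat curve}, Invent. Math. \textbf{93} (1988), 637--666.

\bibitem[Mil06]{Milne}
J.~S.~Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[Mor23]{Morgan}
A.~Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, preprint, 2023.

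\bibitem[NSW08]{NSW}
J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PS99]{PS}
B.~Poonen and M.~Stoll, \emph{The Cassels-Tate pairing on polarized abelian varieties}, Ann. of Math. (2) \textbf{150} (1999), 1109--1149.

\bibitem[Shi98]{Shimura}
G.~Shimura, \emph{Abelian varieties with complex multiplication and modular functions}, Princeton University Press, 1998.

\bibitem[SW22]{SW}
A.~Shnidman and A.~Weiss, \emph{Elements of prime order in Tate-Shafarevich groups of abelian varieties over $\Q$}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[Smi22]{Smith}
A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem[Ste04]{Stein}
W.~A.~Stein, \emph{Shafarevich-Tate groups of nonsquare order}, in Modular curves and abelian varieties, Progr. Math. \textbf{224}, Birkh\"auser, 2004.

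\bibitem[Sto98]{Stoll}
M.~Stoll, \emph{On the arithmetic of the curves $y^2=x^l+A$ and their Jacobians}, J. Reine Angew. Math. \textbf{501} (1998), 171--189.

\end{thebibliography}

\end{document}
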